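# The polynomial Birkhoff conjecture in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let Ω be a bounded domain with C² boundary in ℝⁿ, n ≥ 3. We prove that if the billiard in Ω is completely integrable by integrals polynomial in the momenta, then Ω is a solid ellipsoid or the shell between two confocal ellipsoids. There is no assumption on convexity or on the degrees of the integrals. The result also holds with an arbitrary potential, for noncommutative integrability, and in constant curvature. The main step is local: a wall that preserves a complete family of rational integrals consists of pieces of quadrics.

## 1. Introduction

### Previous results

The billiard in an ellipsoid in ℝⁿ has n independent commuting integrals that are polynomial in the momenta. The polynomial Birkhoff conjecture is the converse.

For n = 2 it was posed and partly proved by Bolotin [4]. The work of Bialy–Mironov [3] and Glutsyuk [7] settled it for C² boundaries on all surfaces of constant curvature. Glutsyuk later treated rational integrals in the plane [8]. These proofs analyse the singular and inflection points of a plane algebraic curve. The recently announced proof of the Birkhoff conjecture for a collar of caustics [15] is also planar.

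For n ≥ 3, Berger [2] proved that only quadrics have caustics, and Glutsyuk [9] extended this to space forms. Integrability, however, only gives invariant hypersurfaces in the space of lines. For n ≥ 3 these need not consist of the tangents to a hypersurface of ℝⁿ, so Berger's theorem does not apply. Dragović and Mironov [5] described the surfaces in ℝ³ with a linear integral, and surfaces of revolution with certain quadratic integrals. Mironov and Yin [14] showed that billiards in non-quadratic convex cones can be Liouville integrable if non-polynomial integrals are allowed. To my knowledge, the polynomial conjecture was open in every dimension n ≥ 3.

### Results

For κ = 0, −1, 1, let M = {x ∈ ℝⁿ : 1+κ|x|² > 0}, with kinetic energy

$$H_0=\tfrac12(1+\kappa|x|^2)\big(|p|^2+\kappa\langle x,p\rangle^2\big).$$

This is Euclidean space, hyperbolic space or an open hemisphere, in a chart where geodesics are straight lines. Quadrics and ellipsoids are understood in this chart.

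Consider the billiard with Hamiltonian H₀+V(x) in a connected open set Ω ⊂ M, where V is smooth. A *polynomial integral* is a polynomial in p that commutes with the Hamiltonian and is unchanged by reflection at ∂Ω. Its coefficients are smooth in Ω and continuous up to the boundary.

The billiard is *polynomially integrable* if, for some 1 ≤ k ≤ n, it has 2n−k polynomial integrals, independent at some point, of which the first k commute with all. The case k = n is complete integrability in the sense of Birkhoff [12, §6.1]. The case k < n is noncommutative integrability.

**Theorem 1.** Let n ≥ 3, and let Ω have compact closure in M and C² boundary. If the billiard in Ω is polynomially integrable for some potential V, then the components of ∂Ω are confocal ellipsoids. In particular, in ℝⁿ the domain is a solid ellipsoid or the shell between two confocal ellipsoids.

For V = 0 these tables are known to be integrable (see [17], and [12] for repeated axes). The number of integrals cannot be lowered: every SO(n−1)-invariant table has n−1 independent commuting polynomial integrals.

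Call a finite family F of rational functions of (x,p) *complete* if ker dF is isotropic at a general point.

**Theorem 2.** Let n ≥ 2 and let Γ ⊂ M be a C² hypersurface. Suppose that reflection in Γ preserves a complete family of rational first integrals of the geodesic flow. Then, near each point of an open dense subset, Γ lies in a quadric or a hyperplane.

This statement is local, so it applies on the whole sphere. By Lemma 9 below, it also applies to each smooth face of a polynomially integrable piecewise smooth table. We do not classify the ways in which such faces can meet.

The method also determines the walls for a system with a potential.

**Theorem 3.** Let

$$H=\tfrac12|p|^2+\tfrac\sigma2|x|^2+\sum_i\frac{\mu_i^2}{2x_i^2},$$

with σ and all μᵢ real and nonzero. Suppose that reflection in a C² hypersurface Γ of the positive orthant preserves a complete family of rational first integrals of H. Then, near each point of an open dense subset, Γ has an equation Σ βᵢxᵢ² = β₀.

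### The idea

The argument has a parallel in Jovanović's treatment of ellipsoidal billiards [12]. He lifts the motion to a complex algebraic phase space and descends to a Lax matrix 𝓛(λ) for the Hooke–Rosochatius billiard. On the wall ⟨a⁻¹x,x⟩ = 1, his formulas give

$$J^2=-4\det\mathcal L(0),\qquad J=2\langle a^{-1}x,p\rangle .$$

Thus the Joachimsthal function J is algebraic over the integrals, but changes sign under reflection. The limit J → 0 gives the motion along the wall.

We work on the complex phase space of an unknown wall. Integrability forces the existence of a function that, like J, is algebraic over the field of integrals without belonging to it (Proposition 8). Here we use an Albanese variety. The limit of tangent trajectories then shows that no such function exists if a complex trajectory meets the wall three times (Proposition 6). Jovanović's complex oscillator lift is used directly to prove Theorem 3.

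## 2. Setting

In Sections 2–4, H = ½ Σ gⁱʲ(x)pᵢpⱼ + V(x) has real rational coefficients. They are regular, and g is positive definite, on an open set containing the C² wall Γ = {f = 0}, where df ≠ 0. Let ω be the symplectic form and X the Hamiltonian field of H. Reflection is the map

$$\rho(x,p)=\Big(x,\;p-2\,\frac{Xf}{|df|_g^2}\,df\Big),\qquad x\in\Gamma .$$

It preserves the restriction of p·dx to {f = 0}. A rational function F is *preserved* if F∘ρ = F after clearing denominators.

Let F be a complete family of real rational first integrals preserved by ρ. We may assume that H belongs to F. Let Σ be the proper algebraic set where F is not regular or dF has less than maximal rank. It is invariant under the flow of X. Isotropy of ker dF holds at every point outside Σ, by continuity.

Put

$$T=\{f=Xf=0\},\qquad N=\{z\in T: X^2f(z)\ne0\},\qquad W=\sum_i f_{x_i}\partial_{p_i}.$$

The C¹ manifold T has dimension 2n−2 and is identified with the tangent bundle of Γ. Call Γ *curved* at x if some point of N lies over x. This is an open condition, and it holds wherever the second fundamental form is nonzero.

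Up to sign, W is the Hamiltonian field of f. We have Wf = 0 and W(Xf) = |df|²_g > 0. For (x,p) ∈ T, the function F(x,p+t df) is even in t. Hence

$$dF(W)=0\quad\text{on }T,\text{ wherever }F\text{ is regular}.\tag{1}$$

Since ker dF is isotropic, it follows that

$$\ker dF\subset\ker df\quad\text{on }T\setminus\Sigma.\tag{2}$$

## 3. Integrable walls are algebraic

**Proposition 4.** Every nonempty curved open subset of Γ contains an open piece of an algebraic hypersurface.

*Proof.* We first show that ∂F/∂p has rank n at a general point. Otherwise, on some real open set outside Σ, there is a nowhere zero field η = Σ ηᵢ∂_{pᵢ} in ker dF. Then [X,η] also lies in ker dF. But ω(η,[X,η]) = ±Σ gⁱʲηᵢηⱼ ≠ 0, contradicting isotropy. By (1), N therefore lies in a proper algebraic set.

Restrict to the given curved subset, and suppose that no open piece of it is algebraic. Replace N by a nonempty open subset whose real Zariski closure Y is minimal. Then Y is irreducible, dim Y ≤ 2n−1, and every nonempty open subset of N is Zariski dense in Y.

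The projection pr: Y → ℝⁿ has Zariski dense image. So there is z ∈ N at which Y is smooth and pr is a submersion. Near z, the set Y ∩ {f = 0} is a hypersurface in Y containing N. Hence dim Y = 2n−1, and N = Y ∩ {f = 0} near z.

At z, both X and W annihilate f. Neither annihilates Xf, so neither is tangent to N. Both are therefore transverse to Y. Since Σ is flow invariant and has no interior, Y is not contained in Σ. Moving z within N, we may assume z ∉ Σ.

Now F|_Y has constant rank near z. Choose a small semialgebraic neighbourhood Y₀ of z in Y in which its fibres are connected, and put N₀ = Y₀ ∩ {f = 0}. By (2), a smooth field ξ tangent to these fibres satisfies ξf = 0 on N₀. Thus |ξf| ≤ C|f| locally, and the flow of ξ preserves N₀. So N₀ is a union of fibres.

Moreover, by (1), at each point of N₀ some vector X+λW is tangent to the fibre. It projects to the velocity ẋ.

Choose a nonempty semialgebraic set A ⊂ pr(N₀) of the largest possible dimension e. Let A′ be the projection of the union of all fibres of F|_{Y₀} that meet pr⁻¹(A). Then A′ is semialgebraic and A ⊂ A′ ⊂ pr(N₀), so dim A′ = e. Hence there is a ∈ A near which A′ is a smooth manifold of dimension e.

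The fibre through any point of N₀ over a projects into A′. So the velocity at that point lies in TₐA′. These velocities fill an open subset of TₐΓ, and therefore e = n−1. Thus A contains an open piece of Γ and lies in an algebraic hypersurface, a contradiction. ∎

## 4. A complex trajectory meets the wall at most twice

After shrinking a curved piece of Γ, we may take f to be a real polynomial that is irreducible over ℂ. The piece is then Zariski dense in S = {f = 0} ⊂ ℂⁿ. Put I = S × ℂⁿ. Reflection is a birational involution of I. We write ρ also for its action on the function field ℂ(I).

Let E ⊂ ℂ(x,p) be the field of all rational first integrals of X. In this section we assume

$$\operatorname{trdeg}_{\mathbb C}E=2n-1.\tag{3}$$

A nonzero element of E has neither a zero nor a pole along I. Indeed, write it as fᵐh, with h a unit along I. Then X(fᵐh) = 0 gives m·Xf = 0 on I, so m = 0.

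Restriction therefore embeds E in ℂ(I), with finite degree D. The field of rational billiard integrals is

$$K=\{h\in E:\rho h=h\text{ in }\mathbb C(I)\}.$$

By Zariski density, K contains F.

Let L be a variety with function field E; its general points represent complex trajectories. On suitable dense Zariski open sets, the inclusion E ⊂ ℂ(I) defines an unramified covering π: I° → L° of degree D. The *chord variety* is

$$\mathcal C=\{(z_1,z_2)\in I^\circ\times I^\circ:\ z_1\ne z_2,\ \pi z_1=\pi z_2\}.$$

**Theorem 5.** If (3) holds and 𝒞 is irreducible, then D ≤ 2.

This follows at once from Propositions 6 and 8.

### 4.1. The limit of tangent trajectories

**Proposition 6.** If 𝒞 is irreducible and D ≥ 3, then K is algebraically closed in ℂ(I).

*Proof.* We use the two involutions at a glancing point, as in Melrose [13]. Fix z₀ ∈ N. Take holomorphic coordinates near z₀ in which X = ∂ₜ. The function f vanishes to order exactly two in t, and df ≠ 0. By Weierstrass preparation, the coordinates (t,b,y) can be chosen so that I = {t² = b}.

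Then (t,y) are coordinates on I, and Xf|_I is a unit times t. The involution ι(t,y) = (−t,y) exchanges the two nearby points of I on one trajectory.

Both ι and ρ fix {t = 0} pointwise. Since Xf∘ρ = −Xf, both send t to −t+O(t²). So δ = ι∘ρ has the form

$$\delta(t,y)=\big(t+O(t^2),\ y+O(t)\big).$$

In particular, composition with δ preserves the leading term in t of every nonzero meromorphic germ.

Let h ∈ ℂ(I) be algebraic over K. Since δ fixes K, all the germs h∘δʲ are roots of one polynomial. Hence h∘δᵐ = h for some m ≥ 1. For u = h∘δ − h, this gives

$$u+u\circ\delta+\dots+u\circ\delta^{m-1}=0.$$

If u were nonzero, the m summands would have the same leading term, which is impossible. So h∘δ = h, that is, h∘ι = h∘ρ.

The pairs (z,ιz), for general z near z₀, fill a subset of 𝒞 that is open in the classical topology. Since 𝒞 is irreducible,

$$h(z_2)=h(\rho z_1)\tag{4}$$

for *every* pair of distinct points in a general fibre of π.

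Given two points of such a fibre, take a third as z₁. Then (4) shows that h has the same value at the first two. Hence h ∈ E. Now (4) reads ρh = h, so h ∈ K. ∎

### 4.2. Invariant forms give invariant functions

We use two classical facts.

* On a smooth affine complex variety, a closed regular 1-form with zero class in H¹(·,ℂ) is the differential of a regular function (Grothendieck [10]).
* A smooth connected complex variety U has a quasi-Albanese morphism α: U → Alb U to a semiabelian variety. It induces an isomorphism on H¹(·,ℂ). Every morphism from U to a semiabelian variety is α followed by a homomorphism and a translation (Iitaka [11]; see [6]).

Recall also that a nonzero semiabelian variety has H¹ ≠ 0. A surjective homomorphism of semiabelian varieties is injective on H¹, because its image on fundamental groups has finite index.

**Lemma 7.** Let A ⊂ B be finitely generated field extensions of ℂ, and let ρ be an involution of B over ℂ. Suppose that a nonzero closed form θ ∈ Ω¹_{A/ℂ} has ρ-invariant image in Ω¹_{B/ℂ}. Then ρ fixes a nonconstant element of A.

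*Proof.* Choose a smooth affine model U of A on which θ is regular. Choose a smooth model U′ of B on which ρ is a regular involution and the map π: U′ → U is a morphism.

If [θ] = 0, write θ = dh. Then ρh − h is a constant that changes sign under ρ, so it is zero.

Otherwise [θ] = α\*ξ for some nonzero ξ ∈ H¹(Alb U,ℂ). Consider the morphism

$$\beta=\alpha\pi\rho-\alpha\pi:\ U'\to\operatorname{Alb}U .$$

It satisfies β\*ξ = 0. The associated homomorphism Alb U′ → Alb U therefore annihilates ξ, so it is not surjective. Let G ≠ 0 be its cokernel.

The induced map γ: U → G is injective on H¹, so it is nonconstant. By construction, γπρ − γπ is a constant c ∈ G. Composing with ρ gives c = −c. Hence (2γ)πρ = (2γ)π.

The map 2γ is still nonconstant, because multiplication by 2 has finite kernel. Pull back a nonconstant rational function from the closure of its image. ∎

### 4.3. The consequence of integrability

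**Proposition 8.** K is not algebraically closed in ℂ(I).

*Proof.* Suppose that it is, and let r = trdeg K. If r = 2n−1, then K = ℂ(I), which is impossible because ρ ≠ id. So m = 2n−1−r ≥ 1.

Choose a transcendence basis h₁ = H, h₂, …, h_r of K. Complete it by y₁, …, y_m to a transcendence basis of E. The functions (h,y,f) are local coordinates on ℂ²ⁿ at a general point of I. In these coordinates X = (Xf)∂_f.

Since K contains a complete family, the level sets of h are isotropic. Therefore

$$\omega=\sum_{i,j}a_{ij}\,dh_i\wedge dy_j+\sum_i b_i\,dh_i\wedge df+\sum_{i<l}c_{il}\,dh_i\wedge dh_l ,\tag{5}$$

with rational coefficients that are regular at a general point of I. Put θᵢ = Σⱼ aᵢⱼ dyⱼ. For i ≥ 2 these forms have three properties.

*They are closed elements of Ω¹_{E/K}.* The contraction of ω with X is ±dh₁, so bᵢ = 0 for i ≥ 2. The coefficient of dhᵢ∧df∧dyⱼ in dω = 0 then gives ∂_f aᵢⱼ = 0, so aᵢⱼ ∈ E. The coefficients of dhᵢ∧dyⱼ∧dy_l show that θᵢ is closed relative to K.

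*One of them is nonzero.* Otherwise, contraction with ω would map the (m+1)-dimensional space ker dh into the line spanned by dh₁. This contradicts nondegeneracy.

*They are ρ-invariant in Ω¹_{ℂ(I)/K}.* Reflection preserves ω|_I and every hᵢ. Restrict (5) to I and compare the coefficients of dhᵢ∧dyⱼ.

Let k be an algebraic closure of K. As an abstract field, k is isomorphic to ℂ. Since K is algebraically closed in ℂ(I) and has characteristic zero,

$$A=E\otimes_Kk\ \subset\ B=\mathbb C(I)\otimes_Kk$$

are fields, finitely generated over k. Lemma 7, applied to a nonzero θᵢ with i ≥ 2, gives a ρ-fixed element of A outside k.

But the K-linear map ρ−1: E → ℂ(I) has kernel K. After tensoring with k, its kernel is exactly k. This is a contradiction. ∎

## 5. Proof of Theorem 2

Put v = p+κ⟨x,p⟩x. The change (x,p) ↦ (x,v) is birational. The components of v and x∧v are the momenta of the Killing fields of M, and

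$$X=(1+\kappa|x|^2)\sum_i v_i\,\partial_{x_i}$$

in the coordinates (x,v). Thus E is generated by the components of v and x−(xₙ/vₙ)v, and (3) holds.

A general fibre of π is the intersection of S with a general line, so D = deg S. A chord consists of two distinct points x,y ∈ S and a vector v = t(y−x). Hence 𝒞 is a Zariski open subset of the irreducible variety S × S × ℂ. Theorem 5 gives deg S ≤ 2.

By Proposition 4, pieces of quadrics are therefore dense in the curved part of Γ. On the interior of its complement the second fundamental form vanishes, so Γ is locally a hyperplane. ∎

## 6. Proof of Theorem 1

### 6.1. Removing the potential

**Lemma 9.** If the billiard in Ω is polynomially integrable, then reflection in ∂Ω preserves a complete family of polynomials in v and x∧v.

*Proof.* Write h⁺ for the part of highest degree in p of a polynomial integral h. It commutes with H₀. It is preserved by reflection, which is linear in p.

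On a connected open subset of M, every Killing tensor is a polynomial in Killing fields [16]. So h⁺ is a polynomial in v and x∧v. Also, the highest parts of commuting integrals commute.

We now use Ziglin's argument [18]. Given independent integrals h₁, …, h_s, we find s polynomials in them whose highest parts are independent. Grade differential forms by the scaling of p, and put

$$e=\sum_i\deg h_i-\deg(dh_1\wedge\dots\wedge dh_s)\ \ge 0 .$$

Each deg hᵢ is positive, since an integral of degree zero is constant.

If e > 0, the polynomials hᵢ⁺ are algebraically dependent. Take a weighted homogeneous relation P(h⁺) = 0 of least weight w, and an index j with ∂ⱼP ≠ 0. By minimality, ∂ⱼP(h⁺) is a nonzero polynomial.

Replace hⱼ by P(h), which has degree less than w. The wedge product is multiplied by ∂ⱼP(h), so its degree rises by exactly w − deg hⱼ. Thus e decreases, and after finitely many steps e = 0.

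Apply this separately to all 2n−k integrals and to the first k. We obtain an independent family F of 2n−k highest parts. We also obtain k independent highest parts that commute with F and with each other. Their Hamiltonian fields span ker dF at a general point, so F is complete. ∎

Fix such a family F, add H₀ to it, and let X be the geodesic field.

Call a quadric Q = {f = 0} *convex* if its second fundamental form is definite at some point. Its homogeneous equation then has signature (n,1), up to sign. So Q is smooth, contains no real line, and has definite second fundamental form everywhere. Let

$$\Phi_Q(x,v)=df(v)^2-2f(x)\operatorname{Hess}f(v,v)$$

be the discriminant of t ↦ f(x+tv). It is a first integral of X that vanishes on the tangent lines of Q.

The quadratic form Φ_Q(x,·) has rank n ≥ 3 for x ∉ Q and rank one for x ∈ Q. This holds for complex x too. Hence Φ_Q is an irreducible polynomial, and it determines Q.

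### 6.2. Each boundary component is an ellipsoid

Let Γ be a component of ∂Ω. Since Γ is compact, its second fundamental form is definite somewhere. Let U be a component of the open set where it is definite. By Theorem 2, open pieces of convex quadrics are dense in U. We must show that they all belong to one quadric.

*Step 1: a nonzero integral vanishes on all tangent vectors of Γ.* Let r be the maximal rank of dF. At a point of T where dF has rank r, (2) shows that df is a linear combination of the dFᵢ. Since df is nonzero and vanishes on the tangent space of T, the map F|_T has rank less than r everywhere.

Apply this over one semialgebraic piece of a quadric in U. The image of that part of T is semialgebraic of dimension less than r. So there is a polynomial P such that R = P(F) vanishes on that part of T, but R is not identically zero.

Let Z ≠ ∅ be the interior of the set of x ∈ Γ for which R vanishes on TₓΓ. Suppose Z ≠ Γ. Then some open coordinate ball B ⊂ Z has a boundary point x₁ ∉ Z.

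The continuous field X − (X²f/|df|²_g)W is tangent to T. It has integral curves by Peano's theorem, and R is constant along them by (1). Their projections to Γ have locally bounded acceleration.

Take x close to x₁, and an initial velocity close to the inward unit normal of B at x₁. The projected curve then enters B, so R vanishes at the initial vector. Thus R vanishes on an open subset of TₓΓ, and hence on all of it. This gives x₁ ∈ Z, a contradiction. So R = 0 on T.

*Step 2: only finitely many quadrics occur.* Suppose that Q shares an open piece with U. The first integral R vanishes along all lines tangent to this piece. These form a subset of dimension 2n−1 in {Φ_Q = 0}, so Φ_Q divides R. Hence only finitely many quadrics Q₁, …, Q_s occur.

*Step 3: only one occurs.* Let Aᵢ be the closure in U of the union of the open pieces lying in Qᵢ. These sets cover U. By continuity, Γ and Qᵢ have the same 2-jet at each point of Aᵢ.

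Suppose that Aᵢ ∩ Aⱼ contains two points. Every 2-plane through them cuts Qᵢ and Qⱼ in smooth conics, with intersection multiplicity at least three at both points. By Bézout's theorem the conics coincide. Hence Qᵢ = Qⱼ.

So distinct sets Aᵢ meet in at most one point. Since dim U ≥ 2, removing finitely many points does not disconnect U. Therefore U lies in a single convex quadric Q.

At a limit point of U, the hypersurfaces Γ and Q have the same 2-jet, so the second fundamental form is still definite. Thus U is closed, and U = Γ. So Γ is a compact component of a real affine quadric, that is, an ellipsoid.

### 6.3. The components are confocal

**Lemma 10.** Let Q = {f = 0} be an ellipsoid in M. Let 𝒜 be the algebra of first integrals in ℝ[x,v] that are preserved by reflection in Q. Then Φ = Φ_Q commutes with 𝒜.

*Proof.* Over Q we have Φ = df(v)², so Φ ∈ 𝒜. Elements of 𝒜 are polynomials in v and x∧v, and so are their brackets. Brackets of first integrals can be computed on the symplectic cross-sections {f = 0, H₀ = const, Xf ≠ 0}, on which ρ is symplectic. Thus 𝒜 is closed under brackets.

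On T, the form dΦ is a multiple of df. So for h ∈ 𝒜, the argument for (1) gives {Φ,h} = 0 on T, and hence along all tangent lines. It follows that

$$\{\Phi,h\}=\Phi h_1,\qquad h_1\in\mathcal A,\qquad \deg_v h_1<\deg_v h .$$

By iteration, h is annihilated by a power of {Φ,·}. So h is polynomial in time along the Hamiltonian flow of Φ.

This flow descends to the space of unit speed geodesics that meet the interior of Q. There the level sets {Φ = c}, c > 0, are compact. So the flow is complete and h is bounded along it. Hence h is constant along it. Applying this to the homogeneous parts of h gives {Φ,h} = 0. ∎

Let Q₁ and Q₂ be two components of ∂Ω, with discriminants Φ₁ and Φ₂. By Lemma 10, both Hamiltonian fields lie in the isotropic space ker dF. Hence {Φ₁,Φ₂} = 0.

At a nonzero tangent vector of Q₂ = {f₂ = 0}, the form dΦ₂ is a nonzero multiple of df₂. So {Φ₁,f₂} = 0 there. This says that, for x ∈ Q₂, the normal to Q₂ is orthogonal to TₓQ₂ with respect to the nondegenerate form Φ₁(x,·).

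Write hyperplanes as ξ₀+⟨ξ′,x⟩ = 0. Let a(ξ) be the quadratic form whose zeros are the tangent hyperplanes of Q₁, and put c(ξ) = κξ₀²+|ξ′|². By definition, the quadrics confocal with Q₁ have the tangential equations a−λc = 0.

On the space of hyperplanes through x, the form c is proportional to the dual of the metric, and a is proportional to the dual of Φ₁(x,·). Let ξ(x) be the tangent hyperplane of Q₂. The orthogonality just found becomes

$$a(\xi,\eta)=\lambda(x)\,c(\xi,\eta)\quad\text{for all hyperplanes }\eta\text{ through }x .$$

Every derivative of ξ along Q₂ is such an η, and so is ξ itself. Hence d(a(ξ)/c(ξ)) = 0. So λ is constant, and Q₂ is confocal with Q₁.

In ℝⁿ, confocal ellipsoids are nested, so a connected domain has at most two boundary components. This proves Theorem 1. ∎

## 7. Proof of Theorem 3

Following [12, §6.3], lift the motion to the complex harmonic oscillator

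$$z_j(t)=Cx_j+s\Big(p_j+\frac{\mathrm i\mu_j}{x_j}\Big),\qquad C=\cos(\sqrt\sigma\,t),\quad s=\frac{\sin(\sqrt\sigma\,t)}{\sqrt\sigma}.$$

Put uⱼ = xⱼ² and qⱼ = xⱼpⱼ. The value of uⱼ at time t is uⱼ′ = zⱼ(t)z̄ⱼ(t). Therefore

$$(Cu_j+sq_j)^2=u_ju_j'-\mu_j^2s^2,\qquad C^2+\sigma s^2=1 .\tag{6}$$

These algebraic identities remain true for complex data and complex time. With τ = exp(2i√σ t), they give

$$u_j(t)=a_j+b_j\tau+c_j\tau^{-1},\qquad a_j^2-4b_jc_j=\mu_j^2/\sigma .\tag{7}$$

The functions (a,b) are birational coordinates on (u,q)-space, and the flow is (a,b) ↦ (a,τb).

On a general trajectory, the uⱼ have simple zeros at distinct values of τ. Continuation around a zero of uⱼ changes the sign of (xⱼ,pⱼ) only. So every rational first integral is invariant under these sign changes, and is rational in (u,q).

We may therefore work in the canonical coordinates uⱼ and Pⱼ = qⱼ/(2uⱼ). In them

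$$H=\sum_j\Big(2u_jP_j^2+\frac{\sigma u_j}2+\frac{\mu_j^2}{2u_j}\Big),$$

which has the form required in Section 2. The field E = ℂ(aⱼ, bⱼ/b₁) satisfies (3).

By Proposition 4, every curved open subset of Γ contains a piece of an irreducible hypersurface S in u-space. Suppose that S has degree d ≥ 2. Substituting (7) into its equation shows that D = 2d ≥ 4.

The chord variety is the image of an open subset of the variety defined by (6), with u,u′ ∈ S and s ≠ 0. This variety is a finite flat cover of

$$S\times S\times\{C^2+\sigma s^2=1,\ s\neq0\},$$

obtained by adjoining the square roots of the n functions uⱼuⱼ′−μⱼ²s².

Since S is not a hyperplane, no uⱼ and no ratio uⱼ/u_l with j ≠ l is constant on S. So, for general (u,u′), these n functions have simple and pairwise disjoint zeros on the conic C²+σs² = 1. No product of a nonempty set of them is a square. By Kummer theory the cover is irreducible, and hence so is 𝒞. This contradicts Theorem 5. Thus d = 1, which is the required equation.

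It remains to consider an open piece of Γ that is nowhere curved. It lies locally in a hyperplane ⟨ν,x⟩ = ν₀. The condition X²f = 0 becomes

$$\sum_j\nu_j\mu_j^2x_j^{-3}=\sigma\nu_0$$

on that hyperplane. If only one νⱼ is nonzero, the hyperplane is xⱼ = const. Otherwise the poles must cancel, which forces some ratio xⱼ/x_l to be constant. In both cases the piece has an equation Σ βⱼxⱼ² = β₀. ∎

## References

Standard facts about semialgebraic sets are taken from [1].

1. J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.
2. M. Berger, Seules les quadriques admettent des caustiques, *Bull. Soc. Math. France* 123 (1995).
3. M. Bialy, A. E. Mironov, Angular billiard and algebraic Birkhoff conjecture, *Adv. Math.* 313 (2017); Algebraic Birkhoff conjecture for billiards on sphere and hyperbolic plane, arXiv:1602.05698.
4. S. V. Bolotin, Integrable Birkhoff billiards, *Vestnik Moskov. Univ. Ser. I* (1990), no. 2; Integrable billiards on surfaces of constant curvature, *Math. Notes* 51 (1992).
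5. V. Dragović, A. E. Mironov, On differential equations of integrable billiard tables, arXiv:2207.09585.
6. O. Fujino, On quasi-Albanese maps, arXiv:2402.04595.
7. A. Glutsyuk, On polynomially integrable Birkhoff billiards on surfaces of constant curvature, *J. Eur. Math. Soc.* 23 (2021).
8. A. Glutsyuk, On rationally integrable planar dual and projective billiards, preprint, 2021; see also arXiv:2301.00464.
9. A. Glutsyuk, On commuting billiards in higher-dimensional spaces of constant curvature, arXiv:1807.10567.
10. A. Grothendieck, On the de Rham cohomology of algebraic varieties, *Publ. Math. IHÉS* 29 (1966).
11. S. Iitaka, Logarithmic forms of algebraic varieties, *J. Fac. Sci. Univ. Tokyo Sect. IA* 23 (1976).
12. B. Jovanović, The Jacobi–Rosochatius problem on an ellipsoid: the Lax representations and billiards, *Arch. Ration. Mech. Anal.* 210 (2013).
13. R. B. Melrose, Equivalence of glancing hypersurfaces, *Invent. Math.* 37 (1976).
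14. A. E. Mironov, S. Yin, Integrable Birkhoff billiards inside cones, arXiv:2501.12843; Integrability of billiards inside cones as a discrete-time Hamiltonian system, arXiv:2603.28347.
15. OpenAI, Rigidity of smooth billiards with a continuous caustic collar, preprint, September 2026, github.com/openai/math.
16. G. Thompson, Killing tensors in spaces of constant curvature, *J. Math. Phys.* 27 (1986).
17. A. P. Veselov, Confocal surfaces and integrable billiards on the sphere and in the Lobachevsky space, *J. Geom. Phys.* 7 (1990).
18. S. L. Ziglin, Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I, *Funct. Anal. Appl.* 16 (1982).
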